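\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{{\bf(\roman{enumi})}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tF}{\widetilde{\mathcal{F}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Large-amplitude nanopteron water waves]{Large-amplitude nanopteron water waves with weak surface tension}
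\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Capillary-gravity wave, generalized solitary wave, nanopteron, large amplitude, singular perturbation}

\begin{document}

\begin{abstract}
We study steady irrotational waves on water of finite depth with weak surface tension. The Euler equations are known to have nanopterons, or generalized solitary waves, when the amplitude is small and the Froude number is close to $1$. We prove that they also exist at large amplitude. Every smooth solitary gravity wave, however close to the highest wave, gives rise to a one-parameter family of symmetric nanopterons for all sufficiently small values of the surface tension $\beta$. These waves lie within $O(\beta)$ of the gravity wave. Their ripples are exact periodic solutions, whose steepness takes every value between $e^{-\sigma/\beta}$ and $\beta^{13}$. Outside a countable set of Froude numbers, the family has the same Froude number as the gravity wave and contains every symmetric steady wave in a neighborhood that does not depend on $\beta$. The main new estimate controls a linearized operator whose resonant wavenumber varies by $O(1/\beta)$ across the wave.
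\end{abstract}

\maketitle

\section{Introduction}

\subsection{The water wave equations}
Consider a two-dimensional irrotational flow of an ideal fluid over a flat bed. In a frame that moves with a traveling wave, the fluid fills the region $0<Y<d+\eta(X)$, and its stream function satisfies
\begin{equation}\label{euler}
\begin{cases}
\Delta\psi=0, &0<Y<d+\eta,\\
\psi=0, &Y=0,\\
\psi=cd,\quad \dfrac12|\nabla\psi|^2+g\eta-\dfrac{\mathsf T\eta''}{(1+\eta'^2)^{3/2}}=\dfrac{c^2}{2}, &Y=d+\eta.
\end{cases}
\end{equation}
Here $g$ is gravity, $\mathsf T$ is the surface tension divided by the density, and $c$ and $d$ are the speed and depth of a uniform stream with the same flux and Bernoulli constant.

When $\mathsf T=0$ there are solitary waves of large amplitude. Amick and Toland \cite{AT81} constructed a continuum of them that leaves the uniform stream and approaches a highest wave, whose crest is a stagnation point. When $\mathsf T$ is small and positive, a short capillary wave travels at the speed of the solitary wave. One then expects a \emph{nanopteron} \cite{Boy98}, or generalized solitary wave: a localized core that tends at infinity to a small periodic ripple.

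Nanopterons of \eqref{euler} were constructed by Beale \cite{Bea91}, Sun \cite{Sun91}, and Iooss and Kirchg\"assner \cite{IK92}. Sun and Shen \cite{SS93} and Lombardi \cite{Lom97} showed that the ripple can be exponentially small. These are all long wave theorems. The speed is close to $\sqrt{gd}$, and the core is a KdV soliton of vanishing amplitude. More recent constructions for model equations \cite{JW20,Fav26} also have a KdV core. At finite amplitude, nanopterons of \eqref{euler} have been computed since the work of Hunter and Vanden-Broeck \cite{HV83}; see \cite{CVL02,CDD15}. The related parasitic ripples on steep periodic waves have been described by formal asymptotics \cite{LH63,ST22}. To our knowledge, there has been no existence proof for nanopterons of \eqref{euler} outside the small-amplitude regime.

\subsection{Nondimensionalization}
We measure lengths in units of $d$ and velocities in units of $c$. This replaces $(c,d,g,\mathsf T)$ in \eqref{euler} by $(1,1,\alpha,\beta)$, where
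$$
\alpha:=\frac{gd}{c^2}\qquad\text{and}\qquad\beta:=\frac{\mathsf T}{c^2d}.
$$
The Froude number is $F=\alpha^{-1/2}$ and the Bond number is $\beta/\alpha$. Our only small parameter is $\beta$.

\subsection{Main results}
We state our result informally here. The precise versions are Theorem \ref{main} and Corollary \ref{physical}.

\begin{theorem}\label{informal}
Let $\eta_0$ be any solitary gravity wave without stagnation points, and let $F_0$ be its Froude number. There is $\sigma>0$ such that the following hold for all sufficiently small $\beta>0$.
\begin{itemize}
\item The equations \eqref{euler} have a symmetric solution with $F=F_0+O(\beta)$ and $\eta=\eta_0+O(\beta)$ in every $C^n$ norm. At $\pm\infty$ it converges exponentially to a nonconstant periodic wave, with wavelength asymptotic to $2\pi\beta$ and steepness $e^{-\sigma/\beta}$.
\item This solution belongs to a one-parameter family, along which the steepness of the ripple varies continuously and takes each value in $[e^{-\sigma/\beta},\beta^{13}]$ at least twice. At most one member of the family has no ripple.
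\item If $F_0$ lies outside a fixed countable set, then $F=F_0$ along the family. The family then contains all symmetric steady waves with parameters $F_0$ and $\beta$ in a neighborhood of the gravity wave that is independent of $\beta$.
\end{itemize}
\end{theorem}

The first two statements need no smallness or nondegeneracy assumption on the gravity wave, and no small values of $\beta$ are excluded. We do not optimize $\sigma$ or the powers of $\beta$, and we do not decide whether a member without ripple occurs.

We use the ansatz of Beale \cite{Bea91} and of Amick and Toland \cite{AT92}, in which an exact periodic solution of unknown amplitude is added to a localized function. In the long wave limit, the core barely affects the ripple, and the resonant operator has constant coefficients to leading order. That fails for a large core. Where the surface speed is $q(x)$, the ripple has wavenumber close to $q(x)/\beta$ in conformal variables. The linearization therefore resonates on a whole band of wavenumbers, and it is nonlocal. Hoffman and Wright \cite{HW17} met a resonant operator with variable coefficients in a lattice problem, where it is a Schr\"odinger operator. We control the low frequencies by inverting the pure gravity linearization in Sobolev spaces of negative order. This reduces the high frequencies to a first-order differential equation and yields an inverse bounded by a power of $1/\beta$. An approximate solution with exponentially small residual compensates for that loss.

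To build the approximate solution we truncate high frequencies, as in the exponential averaging of Matthies and Scheel \cite{MS03}, and we prove its analyticity with Angenent's parameter trick \cite{Ang90}. We estimate the nonlinearity at sums of localized and periodic functions by iterating the fundamental theorem of calculus, as Faver \cite{Fav20} does for lattices.

\section{The Traveling Wave Equations}

\subsection{Conformal variables}
For an integer $s$ and a weight $W$, let $H^s(W):=\{f: Wf\in H^s(\R)\}$. We write $H^s_\nu:=H^s(\cosh^\nu x)$, with norm $\norm{\cdot}_{s,\nu}$, and $E^s_\nu$ for its real, even elements. Positive $\nu$ enforces decay and negative $\nu$ permits growth. The space $U^s$ has the norm $\sup_a\norm{f}_{H^s(a,a+1)}$, and $U:=U^1$. With $D=-i\partial_x$, put
$$
\T:=i\tanh D,\qquad G:=D\tanh D,\qquad M:=\frac{\tanh D}{D}.
$$
These operators preserve real functions. The first reverses parity and the others preserve it. Their mapping properties are in Appendix \ref{spaces}.

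Let $\zeta=x+iy$ be the complex potential, $0<y<1$, and let $Z(\zeta)=X+iY$. Then $\log Z'$ is analytic and is real on $y=0$. If $\tau$ is its real part on $y=1$, then
\begin{equation}\label{extension}
\log Z'(\cdot+iy)=e^{-yD}\sech(D)\tau,\qquad \log Z'(\cdot+i)=\tau+i\theta,\qquad\theta:=\T\tau.
\end{equation}
The speed on the surface is $e^{-\tau}$, the inclination is $\theta$, and the curvature is $e^{-\tau}\theta'=-e^{-\tau}G\tau$. Integrating $\re Z'$ in $y$ gives the elevation
$$
\Y(\tau):=M(e^\tau\cos\theta-1),\qquad\text{with}\qquad\partial_x\Y(\tau)=e^\tau\sin\theta.
$$
After multiplication by $e^\tau$, the Bernoulli condition becomes
\begin{equation}\label{tw}
\beta G\tau+\F(\tau,\alpha)=0,\qquad \F(\tau,\alpha):=-\sinh\tau+\alpha\cH(\tau),\qquad\cH(\tau):=e^\tau\Y(\tau).
\end{equation}
Conversely, let $\tau\in U$ be a real solution with $\beta>0$ and $\sup|\theta|<\pi/2$. It is smooth by \eqref{elliptic}. The function $Z$ given by \eqref{extension} and $Z(0)=0$ has $\re Z'>0$, so it is injective, the surface is a graph, and we recover a solution of \eqref{euler}.

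The derivative of $\F$ in $\tau$ is
\begin{equation}\label{derivative}
\F_\tau(\tau,\alpha)=-q+K,\qquad Ku:=b_0M(b_1u+b_2\T u),
\end{equation}
where
$$
q:=e^{-\tau}-\F(\tau,\alpha),\qquad b_0:=\alpha e^\tau,\qquad b_1:=e^\tau\cos\theta,\qquad b_2:=-e^\tau\sin\theta.
$$
As an identity between operators,
\begin{equation}\label{localized}
\F_\tau(\tau,\alpha)-(\alpha M-1)=(1-q)+(b_0-\alpha)M+b_0M(b_1-1)+b_0Mb_2\T.
\end{equation}
If $\tau$ is bounded in every $H^n_{2\mu}$, then so are the four factors $1-q$, $b_0-\alpha$, $b_1-1$, and $b_2$. In that case \eqref{localized} is bounded from $H^s_{-\mu}$ to $H^s_\mu$.

\subsection{The pure gravity limit}

\begin{definition}
A \emph{solitary gravity wave} is a solution $(\tau_0,\alpha_0)$ of $\F=0$ such that $0<\alpha_0<1$, the function $\tau_0\in U$ is real, even, and nonzero, both $\tau_0$ and $\theta_0=\T\tau_0$ vanish at infinity, and $-\pi/2<\theta_0\le0$ on $[0,\infty)$.
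\end{definition}

Up to translation, this covers every classical solitary wave of \eqref{euler} with $\mathsf T=0$ and no stagnation. Indeed, such a wave has $F>1$, is symmetric, and decreases on each side of its crest \cite{CS88,KLW21}; see \cite[Section 5]{HHS22}.

We fix one such wave for the rest of the paper. Since $\alpha_0<1$, we can choose $\mu\in(0,1/4]$ and $\delta_0>0$ so that
\begin{equation}\label{mu}
\sup\Big\{\Big|\alpha\frac{\tanh k}{k}\Big| : k\in\Sigma,\ |\alpha-\alpha_0|\le\delta_0\Big\}<1,\qquad\Sigma:=\{k\in\C:|\im k|\le2\mu\}.
\end{equation}
We always take $|\nu|\le2\mu$, so $\alpha M-1$ is invertible on $H^s_\nu$ and on $U^s$. From now on $C$ and $c$ are positive constants that may depend on the wave but not on $\beta$, and $\beta$ is sufficiently small. The next result is proved in Appendix \ref{core appendix}.

\begin{proposition}\label{gravity}
Let $H^\infty_{2\mu}:=\bigcap_nH^n_{2\mu}$. Then $\tau_0\in H^\infty_{2\mu}$, and $\F_\tau(\tau_0,\alpha_0)$ is Fredholm of index zero on every $H^s_\nu$ and $E^s_\nu$. If $u\in H^s_\nu$ and $\F_\tau(\tau_0,\alpha_0)u\in H^\infty_{2\mu}$, then $u\in H^\infty_{2\mu}$.
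\end{proposition}

\subsection{Selection of the Froude number}
Call the wave \emph{nondegenerate} if $\F_\tau(\tau_0,\alpha_0)$ is injective on $E^1_0$. This fails wherever the Froude number turns along a smooth branch. To include such waves we allow $\alpha$ to vary. The following lemma treats variations that preserve $\alpha e^{3\tau(0)}$, which is proportional to the parameter in Nekrasov's equation \cite{AT81}.

\begin{lemma}\label{injective}
If $u\in E^1_0$ and $\F_\tau(\tau_0,\alpha_0)u=3\alpha_0u(0)\cH(\tau_0)$, then $u=0$.
\end{lemma}

\begin{proof}
We drop the subscript $0$, so that $q=e^{-\tau}$. By Proposition \ref{gravity}, $u\in H^\infty_{2\mu}$. The identity
\begin{equation}\label{nekrasov}
e^{-\tau}\big(e^{-\tau}\F(\tau,\alpha)\big)'=\tfrac13(e^{-3\tau})'+\alpha\sin\T\tau
\end{equation}
holds for all $\tau\in H^2$ and all $\alpha$. At the wave it gives $(q^3)'=-3\alpha\sin\theta$. Differentiate \eqref{nekrasov} at the wave in the direction $(u,-3\alpha u(0))$. With $h:=u-u(0)$ and $v:=q^3h$, we obtain
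\begin{equation}\label{v eqn}
v'=\alpha\cos\theta\,\T u.
\end{equation}

Next we apply the classical minimum principle to the pressure
$$
\cP:=\tfrac12(1-|Z'|^{-2})-\alpha(\im Z-1).
$$
It is superharmonic in the strip, vanishes on $y=1$, and tends to $\alpha(1-y)$ at infinity. On $y=0$ we have $\cP_y=-\alpha Z'<0$, so no minimum occurs there. Hence $\cP\ge0$, and on $y=1$ we get $0\le-q\cP_y=q^3\theta'+\alpha\cos\theta$. Therefore
$$
(q^3\cos\theta)'=-\sin\theta\,(3\alpha\cos\theta+q^3\theta')\ge0\qquad\text{for }x>0.
$$
It follows that $V:=\coth(\pi x/2)/(q^3\cos\theta)$ has $V'<0$ on $(0,\infty)$. Also $V(\infty)=1$.

Let $f(\cdot+iy):=e^{-yD}\sech(D)u$. Since $f(i)=u(0)$, the analytic function $(f(\zeta)-u(0))^2\tanh(\pi\zeta/2)$ is continuous on the closed strip. It is real on $y=0$ and tends to $\pm u(0)^2$ as $x\to\pm\infty$. On $y=1$ its imaginary part is the even function $2h\,\T u\coth(\pi x/2)$. Cauchy's theorem on long rectangles gives
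$$
\int_0^\infty2h\,\T u\coth(\pi x/2)\,dx=u(0)^2.
$$
By \eqref{v eqn}, the integrand equals $V(v^2)'/\alpha$. As $v=O(x^2)$ near $0$ and $v(\infty)=-u(0)$, integration by parts yields
$$
(1-\alpha)u(0)^2+\int_0^\infty(-V')v^2\,dx=0.
$$
Since $\alpha<1$, both $u(0)$ and $v$ vanish, and so $u=0$.
\end{proof}

\begin{proposition}\label{selection}
\begin{enumerate}
\item There is a real, even $\varphi\in C_c^\infty(-1,1)$ such that, with $\lambda(u):=\int\varphi u\,dx$, the operator
$$
A_0u:=\F_\tau(\tau_0,\alpha_0)u+\lambda(u)\cH(\tau_0)
$$
is invertible on every $E^s_\nu$. For a nondegenerate wave we may, and do, take $\varphi=0$.
\item The values of $\alpha$ at which some solitary gravity wave is degenerate form a countable set.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{injective} and the Fredholm property, $A_0$ is invertible on $E^1_0$ when $\varphi$ is $-3\alpha_0$ times the Dirac mass. It remains invertible when we approximate this distribution in $H^{-1}$ by a test function. On $E^s_\nu$ the index of $A_0$ is zero, and its kernel lies in $E^1_0$ by Proposition \ref{gravity}. This proves (i).

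By the same lemma, $(\tau,\alpha)\mapsto(\F(\tau,\alpha),\alpha e^{3\tau(0)})$ is a local analytic diffeomorphism of $E^1_0\times\R$ at every solitary gravity wave. So the zeros of $\F$ near that wave form an analytic arc whose tangent line is the kernel of the full derivative of $\F$. Countably many such arcs cover all the waves, because $E^1_0$ is separable. At a degenerate wave the tangent has the form $(u,0)$, so $\alpha$ has a critical point along the arc. An analytic function on an interval has countably many critical values, which proves (ii).
\end{proof}

We put $\alpha[\tau]:=\alpha_0+\lambda(\tau-\tau_0)$ and $\tF(\tau):=\F(\tau,\alpha[\tau])$. Then $\tF'(\tau_0)=A_0$, and the equation that we solve is
\begin{equation}\label{problem}
\beta G\tau+\tF(\tau)=0.
\end{equation}
For a nondegenerate wave this is just \eqref{tw} with $\alpha=\alpha_0$.

\subsection{The refined core}
The gravity wave solves \eqref{problem} with an error of size $\beta$, which is too large for our purposes. We improve it in Appendix \ref{core appendix}.

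\begin{proposition}\label{core}
There are $\sigma>0$ and real, even functions $\tau_\beta$ such that, with $\ep:=e^{-2\sigma/\beta}$ and for every $s$,
$$
\norm{\tau_\beta-\tau_0}_{s,2\mu}\le C_s\beta\qquad\text{and}\qquad\norm{\beta G\tau_\beta+\tF(\tau_\beta)}_{s,2\mu}\le C_s\ep.
$$
\end{proposition}

\section{Periodic Solutions}

The linearization of \eqref{tw} at $\tau=0$ has the even symbol
$$
\ell_\alpha(k):=\beta k\tanh k-1+\alpha\frac{\tanh k}{k}.
$$
The ripples bifurcate from its positive zero. In this section $\alpha$ and $\alpha'$ lie within $\delta_0$ of $\alpha_0$. The proofs are in Appendix \ref{periodic appendix}.

\begin{lemma}\label{dispersion}
The symbol $\ell_\alpha$ has a real zero $\omega_\alpha=\beta^{-1}+O(1)$, and
$$
|\ell_\alpha(k)|\ge c\beta|k-\omega_\alpha|\qquad\text{for }k\in\Sigma,\ \re k\ge0.
$$
Moreover, $|\omega_\alpha-\omega_{\alpha'}|\le C|\alpha-\alpha'|$.
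\end{lemma}

\begin{theorem}\label{periodic}
There is $a_0>0$, independent of $\beta$, with the following property. For $0\le a\le a_0$ there are a real, even, $2\pi$-periodic function $\Phi_{a,\alpha}\in H^1_{\rm per}$ and a number $\Omega_{a,\alpha}$, both continuous in $(a,\alpha)$, such that
$$
p_{z,\alpha}(x):=\Phi_{|z|,\alpha}(\Omega_{|z|,\alpha}x+\arg z),\qquad z\in\C,\ |z|\le a_0,
$$
solves \eqref{tw}. The first cosine coefficient of $\Phi_{a,\alpha}$ is $a$, and
\begin{gather}
\norm{\Phi_{a,\alpha}-a\cos}_{H^1_{\rm per}}\le Ca^2,\qquad|\Omega_{a,\alpha}-\omega_\alpha|\le Ca/\beta,\label{per1}\\
\norm{p_{z,\alpha}}_U\le C|z|/\beta,\qquad\norm{p_{z,\alpha}-\re(ze^{i\omega_{\alpha'}x})}_{1,-\mu}\le C\beta^{-2}|z|(|z|+|\alpha-\alpha'|).\label{per2}
\end{gather}
\end{theorem}

We call $|z|$ the \emph{steepness} of $p_{z,\alpha}$. By \eqref{per1}, the largest slope of the surface is asymptotic to $|z|$ as $z,\beta\to0$.

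\section{The Nanopteron Equations}

\subsection{Beale's ansatz}
Write $\alpha_\beta:=\alpha[\tau_\beta]$, $\ell:=\ell_{\alpha_\beta}$, $\omega:=\omega_{\alpha_\beta}$, and $e_z(x):=\re(ze^{i\omega x})$. Fix a smooth real function $\chi$ with $\chi=0$ for $x\le1$ and $\chi=1$ for $x\ge2$, and let
$$
(Jv)(x):=\chi(x)v(x)+\chi(-x)v(-x).
$$
We seek a solution of \eqref{problem} in the form
\begin{equation}\label{ansatz}
\tau=\tau_\beta+r+Jp,\qquad p:=p_{z,\alpha_\beta+\gamma},\qquad\gamma:=\lambda(r).
\end{equation}
The unknown is $(r,z)\in E^1_\mu\times\C$, with norm $\norm{(r,z)}:=\norm{r}_{1,\mu}+|z|$. Thus both the steepness and the phase of the ripple are to be found. Since $Jp$ vanishes on the support of $\varphi$, we have $\alpha[\tau]=\alpha_\beta+\gamma$, so the ripple and the full wave have the same Froude number.

Let $L:=\beta G+\tF'(\tau_\beta)$ and define
$$
\cN(r,z):=\beta G\tau+\tF(\tau)-L(r+Je_z).
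$$
We parametrize solutions by their speed at the crest, that is, by $t=r(0)$. The equations are
\begin{equation}\label{nanopteron}
L(r+Je_z)=-\cN(r,z),\qquad r(0)=t.
\end{equation}

\subsection{The linearization at the core}
Our central estimates are the following. They are proved in Appendix \ref{operator appendix}.

\begin{proposition}\label{apriori}
We have
\begin{align}
\norm{u}_{0,-\mu}&\le C\big(\beta^{-1}\norm{Lu}_{0,-\mu}+|u(0)|\big),&&u\in E^1_{-\mu},\label{growing}\\
\norm{u}_{0,\mu}+\beta\norm{u}_{1,\mu}&\le C\beta^{-1}\norm{Lu}_{0,\mu},&&u\in E^1_\mu.\label{decaying}
\end{align}
\end{proposition}

\begin{proposition}\label{solver}
There is a real-linear map $\cS\colon E^0_\mu\times\R\to E^1_\mu\times\C$ such that $(r,z)=\cS(f,t)$ satisfies
$$
L(r+Je_z)=f,\qquad r(0)=t,\qquad\norm{(r,z)}\le C\beta^{-3}(\norm{f}_{0,\mu}+|t|).
$$
Also, $\norm{LJe_z}_{0,\mu}\le C|z|/\beta$ for every $z\in\C$.
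\end{proposition}

To solve \eqref{nanopteron} it therefore suffices to solve
\begin{equation}\label{fixed point}
(r,z)=\cS(-\cN(r,z),t).
\end{equation}

\section{Existence and Properties of Solutions}

\subsection{Existence and uniqueness}
The bounds on $\cN$ are proved in Appendix \ref{nonlinear appendix}.

\begin{proposition}\label{nonlinear}
On the ball $\norm{(r,z)}\le\beta$, the map $\cN$ takes values in $E^0_\mu$, is weakly sequentially continuous, and satisfies
$$
\norm{\cN(r,z)}_{0,\mu}\le C\big(\ep+\beta^{-2}\norm{(r,z)}^2\big).
$$
\end{proposition}

\begin{theorem}\label{main}
Let $(\tau_0,\alpha_0)$ be any solitary gravity wave. There are $\beta_0,\delta,C>0$ such that, for $0<\beta<\beta_0$ and $|t|\le\beta^9$, equation \eqref{problem} has a solution $\tau^t$ of the form \eqref{ansatz}, with $(r,z)=(r_t,z_t)$ and $r_t(0)=t$. These solutions have the following properties.
\begin{enumerate}
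\item $\norm{(r_t,z_t)}\le C\beta^{-3}(|t|+\ep)$ and $|t|\le C\beta^{-3}(|z_t|+\ep)$.
\item $\norm{\tau^t-\tau_0}_U+|\alpha[\tau^t]-\alpha_0|\le C\beta$ and $\norm{\tau^t-\tau^{t'}}_{0,-\mu}\le C|t-t'|$.
\item The steepness $|z_t|$ is continuous in $t$ and vanishes at most once.
\item Every real, even solution $\tau$ of \eqref{problem} with $\norm{\tau-\tau_0}_{U^{11}}\le\delta$ is one of the $\tau^t$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Existence and (i).} Let $R:=C_\star\beta^{-3}(|t|+\ep)$, so that $R\le2C_\star\beta^6$. On the ball $\norm{(r,z)}\le R$, the right side of \eqref{fixed point} has norm at most
$$
C\beta^{-3}(|t|+\ep)+C\beta^{-5}R^2.
$$
This is at most $R$ if we choose $C_\star=2C$ and then take $\beta$ small. The ball is convex, and it is compact and metrizable in the weak topology. The Schauder--Tychonoff theorem gives a fixed point $(r_t,z_t)$. Now apply \eqref{decaying} to $Lr_t=-LJe_{z_t}-\cN(r_t,z_t)$:
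$$
\norm{r_t}_{1,\mu}\le C\beta^{-3}(|z_t|+\ep)+C\beta^{-4}R\norm{(r_t,z_t)}.
$$
Since $\beta^{-4}R=O(\beta^2)$ and $|t|\le C\norm{r_t}_{1,\mu}$, the second bound in (i) follows.

\emph{Proof of (ii).} By \eqref{per2},
\begin{equation}\label{U bound}
\norm{\tau^t-\tau_\beta}_U\le C\beta^{-4}(|t|+\ep)\le\beta^2.
\end{equation}
With Proposition \ref{core} this gives the first bound. Let $\tau_\beta+u_1$ and $\tau_\beta+u_2$ be any real, even solutions of \eqref{problem} with $\norm{u_j}_U\le\beta^2$. Their difference $u=u_1-u_2$ satisfies
\begin{equation}\label{difference}
Lu=-\int_0^1\big(\tF'(\tau_\beta+u_2+su)-\tF'(\tau_\beta)\big)u\,ds.
\end{equation}
Lemma \ref{calculus}(iii) gives $\norm{Lu}_{0,-\mu}\le C\beta^2\norm{u}_{0,-\mu}$. Then \eqref{growing} implies
\begin{equation}\label{unique}
\norm{u_1-u_2}_{0,-\mu}\le C|u_1(0)-u_2(0)|.
\end{equation}
This proves the second bound, and it shows that such a solution is determined by its value at $0$.

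\emph{Proof of (iii).} Let $t_n\to t$. Any weak limit point $(r,z)$ of $(r_{t_n},z_{t_n})$ solves \eqref{fixed point}. By \eqref{unique} it produces the function $\tau^t$. The ripples belonging to $z$ and $z_t$ are then periodic functions whose difference vanishes at $+\infty$, so they are equal. Their largest Fourier coefficients have moduli $|z|/2$ and $|z_t|/2$. Hence $|z_{t_n}|\to|z_t|$.

If $z_t=z_{t'}=0$, take $u_1=r_t$ and $u_2=r_{t'}$. Both have norm at most $\beta^2$ in $E^1_\mu$, so \eqref{difference} gives $\norm{Lu}_{0,\mu}\le C\beta^2\norm{u}_{0,\mu}$. By \eqref{decaying}, $u=0$ and $t=t'$.

\emph{Proof of (iv).} For real, even $u\in U^s$, we use \eqref{localized}, \eqref{mu}, and the invertibility of $A_0$ on $E^s_{-\mu}$ to get
$$
\norm{u}_{U^s}\le C\big(\norm{A_0u}_{U^s}+\norm{u}_{s,-\mu}\big)\le C\norm{A_0u}_{U^s}.
$$
Take $u=\tau-\tau_\beta$ and let $N_0:=\beta G\tau_\beta+\tF(\tau_\beta)$. Then
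\begin{equation}\label{u eqn}
\beta Gu+\tF(\tau_\beta+u)-\tF(\tau_\beta)=-N_0.
\end{equation}
For $1\le s\le10$, the difference $\tF(\tau_\beta+u)-\tF(\tau_\beta)-A_0u$ has $U^s$ norm at most $C(\delta+\beta)\norm{u}_{U^s}$. If $\delta$ is small, it follows that
$$
\norm{u}_{U^s}\le C\big(\beta\norm{u}_{U^{s+1}}+\ep\big),\qquad1\le s\le10.
$$
Thus $\norm{u}_U\le C\beta^{10}$. In particular $t:=u(0)$ satisfies $|t|\le\beta^9$, and \eqref{unique} gives $\tau=\tau^t$.
\end{proof}

\subsection{The free surface}
We now return to the physical variables.

\begin{corollary}\label{physical}
For small $\beta$, each $\tau^t$ gives a solution of \eqref{euler} with $\alpha=\alpha[\tau^t]$ and with an even profile $\eta^t$.
\begin{enumerate}
\item As $X\to\infty$, $\eta^t$ converges exponentially to the profile of a periodic solution of steepness $|z_t|$. If $z_t\ne0$, its wavelength is $2\pi\beta(1+O(\beta))$.
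\item Each number in $[e^{-\sigma/\beta},\beta^{13}]$ equals $|z_t|$ for some $t>0$ and for some $t<0$.
\item If $|z_t|\le e^{-\sigma/\beta}$, then $\norm{\eta^t-\eta_0}_{C^n(\R)}=O(\beta)$ as $\beta\to0$, for every $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{main}(ii) gives $\sup|\T\tau^t|<\pi/2$. So the surface is the graph defined by $\eta^t(X(x))=\Y(\tau^t)(x)$, where $X(x)=\int_0^xe^{\tau^t}\cos\T\tau^t$. The difference $\tau^t-p$ lies in $H^1(e^{\mu x})$, and hence so do $\T(\tau^t-p)$ and $\Y(\tau^t)-\Y(p)$. The two surfaces therefore agree up to a horizontal shift and an error $O(e^{-\mu x})$. With \eqref{per1}, this proves (i).

Theorem \ref{main}(i) gives $|z_0|<e^{-\sigma/\beta}$, and it gives $|z_t|>\beta^{13}$ at $t=\pm\beta^9$. Continuity proves (ii).

In the situation of (iii), Theorem \ref{main}(i) and \eqref{U bound} show that $u=\tau^t-\tau_\beta$ is exponentially small in $U$. By \eqref{u eqn} and \eqref{elliptic}, we have $\norm{u}_{U^{s+1}}\le C_s\beta^{-1}(\norm{u}_{U^s}+\ep)$ whenever $\norm{u}_{U^s}\le1$. By induction $u$ is exponentially small in every $U^s$, so $\norm{\tau^t-\tau_0}_{U^s}=O(\beta)$. The two parametrizations $X(x)$ differ by $O(\beta|x|)$, and all derivatives of $\eta_0$ decay exponentially. The chain rule now gives (iii).
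\end{proof}

Theorem \ref{informal} follows from Theorem \ref{main}, Corollary \ref{physical}, and Proposition \ref{selection}(ii).

\appendix

\section{Function Spaces}\label{spaces}

Here $W$ is either $\cosh^\nu x$ or $e^{\nu x}$ with $|\nu|\le2\mu$, and $\langle k\rangle:=1+|k|$.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item If $h$ is analytic near $\Sigma$ and $|h(k)|\le A\langle k\rangle^m$ on $\Sigma$, then $h(D)$ maps $H^s(W)$ to $H^{s-m}(W)$ with norm at most $CA$. The same holds from $U^s$ to $U^{s-m}$ when both indices are nonnegative.
\item If $b$ is the sum of a constant and $\tilde b\in H^3$, then $[\tanh D,b]$ maps $H^{-2}(W)$ to $H^0(W)$ with norm at most $C\norm{\tilde b}_{H^3}$.
\item For $s\ge1$ and $\nu\ge0$, the maps $\sinh$ and $\cH$ are entire on $U^s$ and on $H^s_\nu$, and they are bounded on bounded sets. If $\mathcal G$ is either map, $n\ge1$, and $\tau$ lies in a bounded subset of $U$, then
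$$
\norm{\mathcal G^{(n)}(\tau)[v,h_2,\dots,h_n]}_{H^0(W)}\le C\norm{v}_{H^0(W)}\prod_{j=2}^n\norm{h_j}_U.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For $\nu\ge0$, the intersection of the two spaces $H^s(e^{\pm\nu x})$ is $H^s_\nu$ and their sum is $H^s_{-\nu}$. A contour shift shows that $h(D)$ is defined consistently on them. So in (i) and (ii) we may take $W=e^{\nu x}$. Conjugation by $W$ turns $h(D)$ into $h(D+i\nu)$, and (i) follows from Plancherel's theorem. For $U^s$ we use the equivalent norm $\sup_a\norm{f(\cdot+a)}_{s,-\mu}$.

The conjugated commutator has a Fourier kernel proportional to $(\tanh(k+i\nu)-\tanh(l+i\nu))\widehat{\tilde b}(k-l)$. The first factor is bounded, and it is $O(e^{-|l|})$ if $|k-l|\le|l|/2$. It is therefore at most $C\langle k-l\rangle^2\langle l\rangle^{-2}$. Young's inequality gives (ii).

The spaces in (iii) are Banach algebras on which $M$ and $\T$ are bounded, which proves the first claim. As in \eqref{derivative}, $\mathcal G'(\tau)v$ is built from $v$ by applying $M$ and $\T$ and multiplying by coefficients. These coefficients are entire functions of $\tau\in U$ with values in $U\subset L^\infty$, bounded on bounded sets. Further derivatives in $\tau$ fall only on them.
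\end{proof}

Since $D=(\tanh D)G+D\sech^2D$, part (i) also gives
\begin{equation}\label{elliptic}
\norm{u}_{s+1,\nu}\le C(\norm{Gu}_{s,\nu}+\norm{u}_{s,\nu}),
\end{equation}
and likewise in $U^s$. Finally, $(J-1)v$ vanishes for $x\ge2$. For $s\in\{0,1\}$, any $v$, and any even $f$, we therefore have
\begin{equation}\label{one sided}
\norm{(J-1)v}_{H^s(e^{\mu x})}\le C\norm{v}_{s,-\mu}\qquad\text{and}\qquad\norm{f}_{s,\mu}\le C\norm{f}_{H^s(e^{\mu x})}.
\end{equation}

\section{The Gravity Wave and the Refined Core}\label{core appendix}

\subsection{Proof of Proposition \ref{gravity}}
Let $A$ be either $\F_\tau(\tau_0,\alpha_0)$ or $\int_0^1\F_\tau(s\tau_0,\alpha_0)\,ds$. We claim that
\begin{equation}\label{decay}
u\in H^0_{-2\mu}\text{ and }Au\in H^0_{2\mu}\quad\Longrightarrow\quad u\in H^0_{2\mu}.
\end{equation}
The operator $M$ has the integrable kernel $\pi^{-1}\log\coth(\pi|x|/4)$. So at $\tau=s\tau_0$ the four factors in \eqref{localized} vanish at infinity, uniformly in $s\in[0,1]$. Split each factor into its restrictions to the outside and the inside of a long interval. This gives $A=\alpha_0M-1+B_1+B_2$, where $B_1$ has small norm on both spaces $H^0_{\pm2\mu}$ and $B_2$ maps $H^0_{-2\mu}$ to $H^0_{2\mu}$. Then $\alpha_0M-1+B_1$ is invertible on both spaces, and \eqref{decay} follows.

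The second choice of $A$ annihilates $\tau_0$, so $\tau_0\in H^0_{2\mu}$. The equation can be written as $e^{-2\tau_0}=1-2\alpha_0\Y(\tau_0)$, and $M$ gains a derivative. By induction $\tau_0\in H^\infty_{2\mu}$.

Now let $A=\F_\tau(\tau_0,\alpha_0)$, for which $q=e^{-\tau_0}$. The difference between $A$ and the invertible operator $q(\alpha_0M-1)$ is
$$
(b_0-\alpha_0q)M+b_0M(b_1-1)+b_0Mb_2\T.
$$
Each term gains a derivative and contains a smooth decaying factor, so it is compact on $H^s_\nu$. Thus $A$ has index zero on $H^s_\nu$ and on $E^s_\nu$. The identity $u=q^{-1}(Ku-Au)$ raises the regularity of $u$ in any fixed weight. Together with \eqref{decay}, it gives the last assertion.\qed

\subsection{Proof of Proposition \ref{core}}
Let $\mathcal X:=H^1_{2\mu}$. Consider Fourier multipliers $\Lambda$ that preserve real, even functions and have norm at most $\delta_1$ on $\mathcal X$. If $\delta_1$ is small, the implicit function theorem gives $\tau_\Lambda\in E^1_{2\mu}$ with
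\begin{equation}\label{truncated}
\Lambda\tau_\Lambda+\tF(\tau_\Lambda)=0,\qquad\norm{\tau_\Lambda-\tau_0}_{\mathcal X}\le C\norm{\Lambda\tau_0}_{\mathcal X}.
\end{equation}

We show that $\tau_\Lambda$ is analytic, uniformly in $\Lambda$. Since $\F_\tau(\tau_0,\alpha_0)$ has index zero, it becomes invertible on $\mathcal X$ after we add a finite rank operator $\Pi u=\sum_j(\int g_ju\,dx)f_j$. By density we may take each $g_j$ to be a polynomial times $e^{-x^2}$. For $(\Lambda,\alpha,f)$ near $(0,\alpha_0,\Pi\tau_0)$, the equation
$$
\Lambda\tau+\F(\tau,\alpha)+\Pi\tau=f
$$
has a unique solution $S(\Lambda,\alpha,f)\in\mathcal X$ near $\tau_0$, and $S$ is bounded and holomorphic. For fixed $\alpha$, the map $\Lambda+\F(\cdot,\alpha)$ commutes with translations. So, after decreasing $\delta_1$, for small real $a$ we have
$$
\tau_\Lambda(\cdot+a)=S\Big(\Lambda,\ \alpha[\tau_\Lambda],\ \sum_j\Big(\int g_j(x-a)\tau_\Lambda(x)\,dx\Big)f_j\Big).
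$$
The right side is bounded and holomorphic on a complex disk $|a|\le2\rho$, where $\rho\in(0,1]$ is independent of $\Lambda$. Cauchy's estimates give $\norm{\partial_x^n\tau_\Lambda}_{\mathcal X}\le Cn!(2\rho)^{-n}$. Summing the Taylor series of $\cosh$, we find that $\tau_\Lambda$ and $\cosh(\rho D)\tau_\Lambda$ are bounded in every $H^s_{2\mu}$, uniformly in $\Lambda$.

Now choose
$$
\Lambda:=\beta G\big(1+\ep\cosh(\rho D)\big)^{-1},\qquad\ep=e^{-2\sigma/\beta}.
$$
On $\Sigma$ we have $|1+\ep\cosh\rho k|\ge1+\frac14\ep e^{\rho|\re k|}$. The symbol of $\Lambda$ is thus bounded both by $C\beta\langle k\rangle$ and by $C(\sigma+\beta)$. Fix $\sigma$ so small that $\norm{\Lambda}\le\delta_1$ for all small $\beta$, and set $\tau_\beta:=\tau_\Lambda$. Then
$$
\beta G\tau_\beta+\tF(\tau_\beta)=(\beta G-\Lambda)\tau_\beta=\ep\Lambda\cosh(\rho D)\tau_\beta,
$$
which proves the bound on the residual.

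By \eqref{truncated}, $\tau_\beta-\tau_0=O(\beta)$ in $\mathcal X$. By interpolation, $\tau_\beta\to\tau_0$ in each $E^s_{2\mu}$ with $s\ge1$. On that space $\tF$ is a local diffeomorphism at $\tau_0$, and $\tF(\tau_\beta)=-\Lambda\tau_\beta=O(\beta)$. Hence $\norm{\tau_\beta-\tau_0}_{s,2\mu}\le C_s\beta$.\qed

\section{Existence of Periodic Solutions}\label{periodic appendix}

\subsection{Proof of Lemma \ref{dispersion}}
By \eqref{mu}, there is $c_1\in(0,1/2)$ such that $|\ell_\alpha(k)|\ge c$ for $k\in\Sigma$ with $|\re k|\le c_1/\beta$. On the convex set $\Sigma\cap\{\re k\ge c_1/\beta\}$ we have $\ell_\alpha'=\beta+O(\beta^2)$, and $\ell_\alpha(1/\beta)=O(\beta)$. So there is a real zero $\omega_\alpha=\beta^{-1}+O(1)$, and $\ell_\alpha(k)=\beta(1+O(\beta))(k-\omega_\alpha)$ on this set. The last claim follows from $|\ell_\alpha(\omega_{\alpha'})|\le C\beta|\alpha-\alpha'|$.\qed

\subsection{Proof of Theorem \ref{periodic}}
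For $\tau(x)=\Phi(\Omega x)$, equation \eqref{tw} reads $\ell_\alpha(\Omega D)\Phi+\cR_\Omega(\Phi)=0$. Here $\cR_\Omega(\Phi)$ is $\F(\Phi,\alpha)-(\alpha M-1)\Phi$ with $D$ replaced by $\Omega D$. It is a power series on the algebra $H^1_{\rm per}$ that starts at second order, with bounds uniform in $\Omega$.

Write $\Phi=a(\cos+\Psi)$, where $\Psi$ is real, even, and has no first harmonic. Use $\xi:=\ell_\alpha(\Omega)\in[-1/5,1/5]$ as an unknown in place of $\Omega$, on the branch through $\omega_\alpha$. Then $\beta\Omega=1+\xi+O(\beta)$ and $0<d\Omega/d\xi\le2/\beta$. Consequently $\ell_\alpha(\Omega n)\ge|n|/5$ for $|n|\ge2$, while $\ell_\alpha(0)=\alpha-1$. The symbols $\tanh(\Omega n)$, $\tanh(\Omega n)/(\Omega n)$, and, for $|n|\ne1$, $1/\ell_\alpha(\Omega n)$ have $\Omega$-derivatives of size $O(\beta)$, uniformly in $n\in\mathbb Z$. So they are uniformly Lipschitz in $\xi$.

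Put $N:=-a^{-1}\cR_\Omega(a(\cos+\Psi))$, with $N=0$ at $a=0$, and let $\pi_1N$ be its first cosine coefficient. The equation becomes
$$
\xi=\pi_1N,\qquad\Psi=\ell_\alpha(\Omega D)^{-1}\big(N-(\pi_1N)\cos\big).
$$
On the set $|\xi|\le1/5$, $\norm{\Psi}_{H^1_{\rm per}}\le1$, the right sides have size and Lipschitz constant at most $Ca$. The contraction principle gives a solution of size $O(a)$, continuous in $(a,\alpha)$. This proves \eqref{per1}.

For \eqref{per2}, use $\norm{\Phi(\Omega\cdot)}_U\le C\beta^{-1}\norm{\Phi}_{H^1_{\rm per}}$. Also use that $e^{i\Omega x}-e^{i\omega_{\alpha'}x}$ and its derivative are bounded by $C\beta^{-1}|\Omega-\omega_{\alpha'}|(1+|x|)$, where $|\Omega-\omega_{\alpha'}|\le C(a/\beta+|\alpha-\alpha'|)$.\qed

\section{Operator Estimates}\label{operator appendix}

\subsection{Proof of Proposition \ref{apriori}}
Let $\nu=\pm\mu$, $u\in E^1_\nu$, and $f:=Lu$. We write $\norm{\cdot}_s$ for $\norm{\cdot}_{s,\nu}$. The coefficients $q$ and $b_j$ are now evaluated at $(\tau_\beta,\alpha_\beta)$. They differ from constants by functions bounded in every $H^n_{2\mu}$, and $q=e^{-\tau_0}+O(\beta)$ is real and bounded away from zero.

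\emph{Low frequencies.} By Propositions \ref{selection} and \ref{core}, the operator $\tF'(\tau_\beta)=A_0+O(\beta)$ has a uniformly bounded inverse on $E^{-1}_\nu$ and on $E^{-2}_\nu$. From $\tF'(\tau_\beta)u=f-\beta Gu$ we get
$$
\norm{u}_{-1}\le C(\norm{f}_0+\beta\norm{u}_0),\qquad\norm{u}_{-2}\le C(\norm{f}_0+\beta\norm{u}_{-1}).
$$
Hence
\begin{equation}\label{low}
\beta\norm{u}_{-1}+\norm{u}_{-2}\le CQ,\qquad Q:=\norm{f}_0+\beta^2\norm{u}_0.
\end{equation}
Write $v_1\equiv v_2$ if $\norm{v_1-v_2}_0\le CQ$. Since $|\lambda(u)|\le C\norm{u}_{-2}$, the equation $Lu=f$ gives
\begin{equation}\label{congruence}
\beta Gu-qu+Ku\equiv0.
\end{equation}

\emph{The nonlocal term.} Apply $Kq^{-1}$ to \eqref{congruence}. The operator $Kq^{-1}K$ gains two derivatives, so \eqref{low} gives $Ku\equiv\beta Kq^{-1}Gu$. With $T:=\tanh D$,
$$
Kq^{-1}G=b_0M(b_1+ib_2T)q^{-1}DT.
$$
Move $D$ to the left until it meets $M$, and use $MD=T$. Then commute the coefficients past $T$ by Lemma \ref{calculus}(ii). Each error is a bounded operator from $H^{-1}_\nu$ to $H^0_\nu$. By \eqref{low},
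\begin{equation}\label{K local}
Ku\equiv\beta q^{-1}b_0(b_1+ib_2T)T^2u.
\end{equation}

\emph{High frequencies.} Let $P:=\frac12(1+T)$ and $w:=Pu=\frac12(u-i\T u)$. Then $u=2\re w$, and $w(0)=u(0)/2$ because $\T u$ is odd. The operator $PT-P=-\frac12\sech^2D$ gains any number of derivatives. The commutators of $P$ with the coefficients map $H^{-2}_\nu$ to $H^0_\nu$. Applying $P$ to \eqref{congruence} and \eqref{K local}, we find
$$
h:=\beta Dw-qw+\beta mw\equiv0,\qquad m:=q^{-1}b_0(b_1+ib_2).
$$
This is the differential equation
$$
w'=i(q/\beta-m)w+ih/\beta.
$$
Since $q$ is real, its propagator has modulus at most $\exp\norm{q^{-1}b_0b_2}_{L^1}\le C$. Therefore
$$
|w(x)|\le C|w(x_0)|+\frac C\beta\Big|\int_{x_0}^x|h|\Big|\qquad\text{for all }x,x_0\in\R.
$$
If $\nu=-\mu$, take $x_0=0$. If $\nu=\mu$, let $x_0\to\pm\infty$ according to the sign of $x$, so that $w(x_0)\to0$. In both cases the integral, multiplied by $e^{\nu|x|}$, is bounded by the convolution of $e^{\nu|x|}|h|$ with $e^{-\mu|x|}$. Young's inequality gives
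$$
\norm{u}_0\le C\big(|u(0)|+\beta^{-1}\norm{f}_0+\beta\norm{u}_0\big),
$$
where the term $|u(0)|$ is absent if $\nu=\mu$. We absorb the last term on the left. Finally, \eqref{elliptic} gives $\beta\norm{u}_1\le C(\norm{f}_0+\norm{u}_0)$.\qed

\subsection{Proof of Proposition \ref{solver}}
By Lemma \ref{dispersion}, $|\ell(k)|\ge c\beta(1+\beta|k|)$ on the lines $\im k=\pm\mu$. So for $h\in H^0(e^{\pm\mu x})$ the equation $\ell(D)u_\pm=h$ has a unique solution in $H^1(e^{\pm\mu x})$, and
\begin{equation}\label{constant}
\norm{u_\pm}_{H^s(e^{\pm\mu x})}\le C\beta^{-1-s}\norm{h}_{H^0(e^{\pm\mu x})},\qquad s=0,1.
\end{equation}
Splitting the data at $x=0$ and taking even parts shows that $\ell(D)\colon E^1_{-\mu}\to E^0_{-\mu}$ is onto. The function $(k^2-\omega^2)/\ell(k)$ is analytic and polynomially bounded on $\Sigma$. So any $v\in H^1_{-\mu}$ with $\ell(D)v=0$ solves $v''+\omega^2v=0$, and the real kernel consists of the functions $e_z$. It follows that $u\mapsto(\ell(D)u,u(0))$ is an isomorphism from $E^1_{-\mu}$ to $E^0_{-\mu}\times\R$.

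By \eqref{localized}, $L-\ell(D)$ maps $H^s_{-\mu}$ to $H^s_\mu$ with a bound independent of $\beta$. In particular it is compact from $E^1_{-\mu}$ to $E^0_{-\mu}$. So $u\mapsto(Lu,u(0))$ has index zero, and by \eqref{growing} it is an isomorphism.

Given $(f,t)$, let $u$ solve $Lu=f$ and $u(0)=t$, and put $n:=\norm{f}_{0,\mu}+|t|$. Then $\norm{u}_{0,-\mu}\le Cn/\beta$, and $h:=\ell(D)u=f-(L-\ell(D))u$ satisfies $\norm{h}_{0,\mu}\le Cn/\beta$. The corresponding solution $u_+$ in \eqref{constant} is real, so $u-u_+=e_z$ for some $z$. We have
$$
|z|\le C\norm{u-u_+}_{L^2(0,1)}\le C\beta^{-2}n.
$$
The function $r:=u-Je_z=u_+-(J-1)e_z$ is even, and $r(0)=t$. By \eqref{one sided} and \eqref{constant},
$$
\norm{r}_{1,\mu}\le C(\beta^{-3}n+\beta^{-1}|z|)\le C\beta^{-3}n.
$$
Set $\cS(f,t):=(r,z)$. The last assertion follows from \eqref{one sided} and the identity $LJe_z=\ell(D)(J-1)e_z+(L-\ell(D))Je_z$.\qed

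\section{The Nanopteron Estimates}\label{nonlinear appendix}

We prove Proposition \ref{nonlinear}. Let $\cR(\tau):=\F(\tau,\alpha_\beta)-(\alpha_\beta M-1)\tau$, so that $\cR(0)=0$ and $\cR'(0)=0$. For $\tau$ as in \eqref{ansatz},
$$
\beta G\tau+\tF(\tau)=\ell(D)\tau+\cR(\tau)+\gamma\cH(\tau),\qquad Lu=\ell(D)u+\cR'(\tau_\beta)u+\lambda(u)\cH(\tau_\beta).
$$
Hence $\cN=N_0+\dots+N_5$, where $N_0=\beta G\tau_\beta+\tF(\tau_\beta)$ and
\begin{align*}
N_1&:=\cR(\tau)-\cR(\tau_\beta+Jp)-\cR'(\tau_\beta)r,\\
N_2&:=\cR(\tau_\beta+Jp)-\cR(\tau_\beta)-\cR(Jp)-\cR'(\tau_\beta)Jp,\\
N_3&:=\cR'(\tau_\beta)J(p-e_z),\\
N_4&:=\gamma\big(\cH(\tau)-\cH(\tau_\beta)-\cH(Jp)\big),\\
N_5&:=\ell(D)J(p-e_z)+\cR(Jp)+\gamma\cH(Jp).
\end{align*}
All of these terms are real and even.

\subsection{The mapping estimate}
Let $n:=\norm{(r,z)}\le\beta$. Then $|\gamma|\le Cn$, and \eqref{per2} gives
$$
\norm{p}_U+\norm{Jp}_U\le Cn/\beta,\qquad\norm{p-e_z}_{1,-\mu}\le Cn^2/\beta^2.
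$$
Every argument of $\cR$ and $\cH$ is thus bounded in $U$, and Lemma \ref{calculus}(iii) applies. Proposition \ref{core} gives $\norm{N_0}_{0,\mu}\le C\ep$. Next,
\begin{align*}
N_1&=\int_0^1\big(\cR'(\tau_\beta+Jp+sr)-\cR'(\tau_\beta)\big)r\,ds,\\
N_2&=\int_0^1\!\!\int_0^1(1-s')\,\cR'''(s\tau_\beta+s'Jp)[\tau_\beta,Jp,Jp]\,ds\,ds',\\
N_4&=\gamma\int_0^1\cH'(\tau_\beta+Jp+sr)r\,ds+\gamma\int_0^1\!\!\int_0^1\cH''(s\tau_\beta+s'Jp)[\tau_\beta,Jp]\,ds\,ds'.
\end{align*}
In each integrand we place the weight on the localized factor $r$ or $\tau_\beta$. This bounds all three terms by $Cn^2/\beta^2$ in $H^0_\mu$. The same bound holds for $N_3$, because $\cR'(\tau_\beta)$ is the operator \eqref{localized}.

For $N_5$ we use that the ripple is an exact solution:
$$
\ell(D)(p-e_z)+\cR(p)+\gamma\cH(p)=0.
$$
Subtracting this identity gives
$$
N_5=\ell(D)(J-1)(p-e_z)+\int_0^1(\cR'+\gamma\cH')\big(p+s(J-1)p\big)(J-1)p\,ds.
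$$
We estimate in $H^0(e^{\mu x})$ and use both parts of \eqref{one sided}:
$$
\norm{N_5}_{0,\mu}\le C\norm{p-e_z}_{1,-\mu}+C(\norm{p}_U+|\gamma|)\norm{p}_{0,-\mu}\le Cn^2/\beta^2.
$$

\subsection{Weak continuity}
Suppose that $(r_j,z_j)$ converges weakly to $(r,z)$ in the ball. Then $r_j\to r$ in $H^0_{-\mu}$ and $\lambda(r_j)\to\lambda(r)$. By Theorem \ref{periodic}, the ripples converge boundedly and locally uniformly, and so in $H^0_{-\mu}$. Lemma \ref{calculus} now shows that $\cN(r_j,z_j)\to\cN(r,z)$ in $H^{-1}_{-\mu}$. The sequence is bounded in $E^0_\mu$, so it converges weakly there.\qed

\end{document}
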